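\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Gal}{\op{Gal}}
\newcommand{\Sel}{\op{Sel}}
\newcommand{\ind}{\op{ind}}
\newcommand{\ord}{\op{ord}}
\newcommand{\rank}{\op{rank}}
\newcommand{\cyc}{\mathrm{cyc}}

\theoremstyle{plain}
\newtheorem{lthm}{Theorem}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Proposition}[Th]{Proposition}
\theoremstyle{definition}
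\newtheorem{assumption}[Th]{Assumption}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Defi}[Th]{Definition}

\begin{document}

\title[Iwasawa invariants over generic $\Z_p$-extensions]{Iwasawa Invariants over generic $\Z_p$-extensions of almost all cyclic fields of degree $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and $K$ a number field with a complex place, totally imaginary if $p=2$.
We prove that for $100\%$ of the cyclic extensions $L/K$ of degree $p$, ordered by conductor, Iwasawa's $\mu$-invariant vanishes for a dense open set of $\Z_p$-extensions of $L$.
In the same sense, the $p$-primary Selmer group of any abelian variety over $K$ with absolutely irreducible $p$-torsion has the conjectured corank and $\mu$-invariant zero.
For ordinary elliptic curves, these are the generic forms of conjectures of B.~Mazur and R.~Greenberg.
We assume neither modularity nor the finiteness of Tate--Shafarevich groups.
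As an application, Kida's formula for Selmer groups holds unconditionally over a dense set of these $\Z_p$-extensions.
\end{abstract}

\maketitle

\section{Introduction}
The Jacobian of a curve over a finite field has only finitely many points of order $p$ over the algebraic closure.
Hence the $p$-ranks of the divisor class groups stay bounded in the tower of constant field extensions.
For a $\Z_p$-extension $F_\infty$ of a number field $F$, the corresponding statement is the vanishing of the classical invariant $\mu(F_\infty/F)$.
It allows one to treat the $\lambda$-invariant as a genus, and it is the standing hypothesis in the Riemann--Hurwitz formula of Y.~Kida \cite{Kid80}.
K.~Iwasawa conjectured that $\mu=0$ for the cyclotomic $\Z_p$-extension $F^{\cyc}$, and he showed that other $\Z_p$-extensions can have $\mu>0$.
The classical result in this direction is the following.

\begin{lthm}[\cite{FW79,Iwa73}]
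If $F$ is a Galois extension of $p$-power degree of a totally imaginary abelian number field, then $\mu(F^{\cyc}/F)=0$.
\end{lthm}

There is a parallel picture for an elliptic curve $E_{/F}$ with good ordinary reduction at $p$.
B.~Mazur conjectured in \cite{Maz72} that the $p$-primary Selmer group over $F^{\cyc}$ is $\Lambda$-cotorsion.
For $F=\Q$ and $E[p]$ irreducible, R.~Greenberg conjectured that its $\mu$-invariant is zero \cite[Conjecture~1.11]{Gre99}.
Both properties are assumed in the analogue of Kida's formula due to Y.~Hachimori--K.~Matsuno \cite{HM99}, and in its extension to general $\Z_p$-extensions by D.~Kundu--A.~Ray \cite{KR22}.

The general results on these questions come from $L$-functions, and so they concern special base fields.
Mazur's conjecture for $E_{/\Q}$ over abelian fields is a theorem of K.~Kato \cite{Kat04}.
In recent preprints, Greenberg's conjecture is proven for all but finitely many $p$ by H.~Geng--S.~Zhai \cite{GZ26}, and related results over abelian fields are obtained by V.~Pa\c{s}ol--G.~\c{T}urca\c{s} \cite{PT26}.
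For non-cyclotomic towers over imaginary quadratic and CM fields, there are vanishing theorems of R.~Gillard, L.~Schneps, V.~Vatsal, R.~Pollack--T.~Weston and H.~Hida \cite{Gil85,Sch87,Vat03,PW11,Hid10}.

Over an arbitrary number field, it is natural to let the $\Z_p$-extension vary.
Following Greenberg \cite{Gre73}, the $\Z_p$-extensions of $F$ form a $p$-adic projective space.
We say that a property holds for a \emph{generic} $\Z_p$-extension if it holds on a dense open subset of this space.
The variation of Iwasawa invariants has been studied by V.~Baba\u{\i}cev and P.~Monsky \cite{Bab80,Mon81} for class groups, and in \cite{Kle21,AABG26} for Selmer groups.
These works show that vanishing spreads from one $\Z_p$-extension to others, but they need one to start from.
In this article, we prove generic vanishing for almost every cyclic extension of degree $p$ of a given field.

In the introduction we state the results only for class groups and elliptic curves.
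Let $K$ be a number field with at least one complex place, and with no real place if $p=2$.
We say that a property holds for \emph{almost all} $L$ if there is a $c>0$ such that, among the cyclic extensions $L/K$ of degree $p$ whose conductor has norm at most $X$, the proportion for which it fails is $O((\log X)^{-c})$.

\begin{lthm}\label{thm class}
For almost all $L$, a generic $\Z_p$-extension $L_\infty/L$ satisfies $\mu(L_\infty/L)=0$.
\end{lthm}

\begin{lthm}\label{thm elliptic}
Let $E_{/K}$ be an elliptic curve such that $E[p]$ is absolutely irreducible.
For almost all $L$ and a generic $\Z_p$-extension $L_\infty/L$, the Selmer group $\Sel(E/L_\infty)$ has $\mu$-invariant zero and
\[
\op{corank}_\Lambda\Sel(E/L_\infty)=\sum_w [L_w:\Q_p].
\]
Here $w$ runs over the primes of $L$ above $p$ at which $E$ has potentially supersingular reduction.
If there are no such primes, then $\Sel(E/L_\infty)$ is cofinitely generated over $\Z_p$, and the rank of $E$ is bounded in $L_\infty/L$.
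\end{lthm}

No hypothesis is made on the Galois closure of $K$, on the splitting of $p$, or on the rank, reduction or modularity of $E$.
The same result holds for abelian varieties, and for a given abelian variety the irreducibility hypothesis can be dropped for all but finitely many $p$ (see Theorem~\ref{thm av}).
For fine Selmer groups it can be dropped for all $p$, which gives the generic form of Conjecture~A of J.~Coates--R.~Sujatha \cite{CS05} (see Theorem~\ref{thm fine}).
Kida's formula then becomes unconditional (see Corollary~\ref{cor kida}).

We do not prove the cyclotomic conjectures.
The $\Z_p$-extensions that we obtain come arbitrarily close to $L^{\cyc}$, but the method does not decide whether $L^{\cyc}$ is one of them.
In this respect the results resemble a theorem of I.~Agol \cite{Ago08}, by which a cohomology class on a suitable $3$-manifold becomes a limit of fibred classes in a finite cover.

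The proof has three steps.
The obstruction to vanishing over $K^{\cyc}$ is a finite dimensional Selmer group with coefficients in a field of Laurent series.
Each character $\psi$ of order $p$ induces a Bockstein pairing on it, and we show that this pairing is rarely degenerate.
Next, an Euler characteristic count produces a $\Z_p$-extension of $L$ whose first layer comes from a character $\psi$ of $K$.
We show that deforming $L^{\cyc}$ in this direction removes the obstruction, provided that $p$ explicit pairings are non-degenerate.
The difficulty is that $L$ dictates which $\psi$ can occur.
The last step is a character sum estimate, which shows that for almost all $L$ every possible $\psi$ is non-degenerate.

The pairings are variants of the height pairings of Mazur--Tate and J.~Nekov\'a\v{r} (see \cite{MT87} and \cite[Chapter~11]{Nek06}).
The link between Bockstein maps and Heisenberg extensions is familiar from the theory of Massey products (see \cite{LLSWW23}).
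The method of linked variables in the last step is due to D.~R.~Heath-Brown \cite{HB93} and \'E.~Fouvry--J.~Kl\"uners \cite{FK07}.
Selmer groups in the same twist families, over a fixed number field, are the subject of the work of A.~Smith \cite{Smi22}.

\section{Basic Notions}\label{sec basic}
We fix a prime $p$, a primitive $p$-th root of unity $\zeta$, and a number field $K$ subject to the following condition.

\begin{assumption}\label{ass K}
The field $K$ has a complex place. If $p=2$, it has no real place.
\end{assumption}

In this section, $F$ is a finite extension of $K$.
For a $\Z_p$-extension $F_\infty/F$, identify the Iwasawa algebra $\Lambda$ with $\Z_p\llbracket T\rrbracket$.
The $\mu$-invariant of a finitely generated $\Lambda$-module $M$ is that of its torsion submodule.
By the structure theorem,
\begin{equation}\label{rank mu}
\rank_{\Lambda/p}(M/pM)\geq \rank_\Lambda M,\quad\text{with equality if and only if }\mu(M)=0.
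\end{equation}
A surjective $\rho\in\Hom(G_F,\Z_p)$ cuts out a $\Z_p$-extension.
This identifies the space of $\Z_p$-extensions with the projective space of $\Hom(G_F,\Q_p)$.

\begin{Defi}
Let $k$ be a finite field of characteristic $p$.
A \emph{datum} is a finite dimensional $k$-representation $V$ of $G_K$, together with a $G_v$-stable subspace $V_v^+$ for each $v\mid p$.
Its \emph{index} is
\[
\ind(V)=\sum_{v\mid p}[K_v:\Q_p]\dim V_v^+-\sum_{v\mid\infty}\dim V^{G_v}.
\]
The dual datum is $V^*=\Hom_k(V,k(1))$, with the annihilators of the $V_v^+$.
By restriction, $V$ gives a datum over $F$, whose index we denote by $\ind_F(V)$.
\end{Defi}

Let $\Sigma$ be a finite set of primes of $F$ containing those above $p$ and those at which $V$ ramifies.
Write $G_\Sigma$ for the Galois group of the maximal extension of $F$ unramified at the finite primes outside $\Sigma$.
Let $R$ be a complete noetherian local $k$-algebra with residue field $k$, and let $N$ be a free $R$-module of finite rank with a continuous action of $G_\Sigma$.
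The \emph{Selmer complex} $C_F(V,N)$ is
\[
\op{Cone}\Big(C^\bullet(G_\Sigma,V\otimes N)\oplus\bigoplus_{v\mid p}C^\bullet(F_v,V_v^+\otimes N)\longrightarrow\bigoplus_{v\in\Sigma}C^\bullet(F_v,V\otimes N)\Big)[-1].
\]
It is a perfect complex of $R$-modules, it commutes with change of the ring $R$, and it satisfies Shapiro's lemma (see \cite[Chapters~4--8]{Nek06} and \cite[\S1.6]{FuKa06}).

Set $\Omega=k\llbracket T\rrbracket$ and $\cK=k((T))$.
For $\rho\in\Hom(G_F,\Z_p)$, let $\Omega(\rho)$ and $\cK(\rho)$ be the modules of rank one on which $g$ acts by $(1+T)^{\rho(g)}$.
Put
\[
H^i_f(F,V,\rho)=H^i\big(C_F(V,\Omega(\rho))\big)\otimes_\Omega\cK .
\]
We call $\rho$ \emph{regular} if it is non-zero on the decomposition group at each $v\in\Sigma$ and on the inertia group at each $v\mid p$.
A character $\rho_{\cyc}$ cutting out $F^{\cyc}$ is regular.
Hence all $\rho$ outside finitely many hyperplanes are regular.

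Let $\rho$ be regular and $v\in\Sigma$.
For any finite $k[G_v]$-module $W$, the groups $H^0$ and $H^2$ of $G_v$ with coefficients in $W\otimes\cK(\rho)$ vanish, and so does $H^1$ if $v\nmid p$.
Therefore $H^i_f(F,V,\rho)=0$ for $i\neq1,2$, and
\[
H^1_f(F,V,\rho)=\ker\Big(H^1(G_\Sigma,V\otimes\cK(\rho))\to\bigoplus_{v\mid p}H^1\big(F_v,(V/V_v^+)\otimes\cK(\rho)\big)\Big).
\]
These groups do not change when $\Sigma$ is enlarged, as long as $\rho$ stays regular.
Poitou--Tate duality \cite[Chapter~6]{Nek06} and the Euler characteristic formulas give
\begin{equation}\label{duality}
\begin{gathered}
H^2_f(F,V,\rho)\simeq \Hom_{\cK}\big(H^1_f(F,V^*,-\rho),\cK\big),\\
\dim H^1_f(F,V,\rho)-\dim H^1_f(F,V^*,-\rho)=\ind_F(V).
\end{gathered}
\end{equation}

Let $\widetilde\Gamma\simeq\Z_p^r$ be the Galois group of the compositum of all $\Z_p$-extensions of $F$, and let $G_F$ act on $k\llbracket\widetilde\Gamma\rrbracket$ tautologically.

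\begin{Lemma}\label{generic lemma}
Suppose that $H^1\big(C_F(V,k\llbracket\widetilde\Gamma\rrbracket)\otimes^{\mathbf L}\mathcal F\big)=0$ for some homomorphism from $k\llbracket\widetilde\Gamma\rrbracket$ to a field $\mathcal F$.
Then $H^1_f(F,V,\rho)=0$ for all $\rho$ in a dense open subset of $\Hom(G_F,\Z_p)$.
\end{Lemma}

\begin{proof}
Write $k\llbracket\widetilde\Gamma\rrbracket=k\llbracket T_1,\dots,T_r\rrbracket$ and $\rho=(\rho_i)\in\Z_p^r$.
For a perfect complex, the vanishing of $H^1$ on fibres is a Zariski open condition.
So there is a non-zero power series $f$ such that $H^1_f(F,V,\rho)=0$ whenever $f\big(((1+T)^{\rho_i}-1)_i\big)\neq0$.
This condition on $\rho$ is open.

To see that it is dense, fix $\rho$.
The series $f\big(((1+T)^{\rho_i}(1+Y_i)-1)_i\big)$ in $T,Y_1,\dots,Y_r$ is non-zero.
A non-zero series is divisible by only finitely many of the prime elements $Y_i-T^{p^n}$.
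We may thus substitute $Y_i=T^{p^{n_i}}$, one variable at a time and with $n_i$ as large as we like, and keep the series non-zero.
The result is the value of $f$ at $(\rho_i+p^{n_i})_i$.
\end{proof}

\section{Preliminary Results}\label{sec prelim}
In this section and the next two, we fix a datum $V$ as follows.

\begin{assumption}\label{ass V}
The representation $V$ is absolutely irreducible and $\ind(V)\leq0$.
\end{assumption}

Fix a finite set $S$ of primes of $K$, containing those above $p$ and those at which $V$ ramifies, such that
\begin{enumerate}
\item the ring $\cO_S$ of $S$-integers is a principal ideal domain,
\item the map $\cO_S^\times/p\to\prod_{v\in S}K_v^\times/p$ is injective.
\end{enumerate}
Every sufficiently large $S$ will do.
Indeed, the kernel in (2) lies in the finite subgroup of $K^\times/p$ of classes with all valuations divisible by $p$, and each non-trivial class is detected at some prime by the Chebotarev density theorem.

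A \emph{character} will mean an element of $\Hom(G_K,\F_p)$, which we also view as a character of the idele class group.
If $\psi$ is unramified at $\ell$, then $\psi(\ell)$ is its value on the arithmetic Frobenius.

\begin{Defi}
A \emph{marked prime} is a pair $\fl=(\ell,\tau)$, where $\ell\notin S$ is a prime of $K$ and $\tau:\cO_\ell^\times\to\F_p$ is a surjective homomorphism.
Thus $N\ell\equiv1\pmod p$.
We put $N\fl=N\ell$.
\end{Defi}

By (1), (2) and class field theory, there is a character $\psi_\fl$ which is unramified outside $S\cup\{\ell\}$ and restricts to $\tau$ on $\cO_\ell^\times$.
We fix one for each $\fl$.
Its restriction $\sigma_\fl$ to $\prod_{v\in S}K_v^\times$ lies in a finite set independent of $\fl$.

Let $\kappa=(1+T)^{\rho_{\cyc}}$ and $m=\dim H^1_f(K,V,\rho_{\cyc})$.
For a character $\psi$, let $g$ act on $\Omega[\epsilon]/(\epsilon^2)$ by $\kappa(g)(1+\epsilon\psi(g))$.
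The connecting map of this extension is the \emph{Bockstein map}
\[
\beta_\psi:H^1_f(K,V,\rho_{\cyc})\longrightarrow H^2_f(K,V,\rho_{\cyc}).
\]
Up to sign, it is cup product with $\psi$ on each term of the cone, so it is additive in $\psi$.
Choose a basis $a_1,\dots,a_m$ of $H^1_f(K,V,\rho_{\cyc})$.
By \eqref{duality} and Assumption~\ref{ass V}, we can choose linearly independent classes $b_1,\dots,b_m\in H^1_f(K,V^*,-\rho_{\cyc})$.
Define
\[
B(\psi)=\big(\langle\beta_\psi a_i,b_j\rangle\big)_{i,j}\in M_m(\cK).
\]
We say that $\psi$ is \emph{degenerate} if $\det B(\psi)=0$.
If $\psi$ is non-degenerate, then $\beta_\psi$ is injective.
When $m=0$, every character is non-degenerate.
For the rest of this section, assume that $m\geq1$.

The class $a_i\cup b_j\in H^2(G_S,\cK(1))=H^2(G_S,\mu_p)\otimes\cK$ is trivial at each $v\in S$, since the local conditions are orthogonal.
It is therefore zero, by (1).
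Represent $a_i$ and $b_j$ by cocycles, and choose continuous cochains $c_{ij}$ on $G_S$ with $dc_{ij}=a_i\cup b_j$.
Explicitly,
\begin{equation}\label{heis}
c_{ij}(gh)=c_{ij}(g)+g\,c_{ij}(h)-\langle a_i(g),g\,b_j(h)\rangle .
\end{equation}
After scaling the $a_i$ and $b_j$ by powers of $T$, we may assume that all these cochains are $\Omega$-integral.
Use $\zeta$ to identify $\cK(1)$ with $\cK$ as a vector space.
If $g\in G_S$ fixes $\zeta$ and $\kappa(g)\neq1$, then $g-1$ is invertible on $V\otimes\cK(\rho_{\cyc})$, and we set
\[
e(g)=\Big(c_{ij}(g)-\big\langle(g-1)^{-1}a_i(g),\,b_j(g)\big\rangle\Big)_{i,j}\in M_m(\cK).
\]

\begin{Lemma}\label{frobenius lemma}
There is a finite subset $\mathcal C\subset M_m(\cK)$ such that, for all but finitely many marked primes $\fl$ and every Frobenius element $g\in G_S$ at $\ell$,
\[
B(\psi_\fl)\in\mathcal C+\F_p^\times\, e(g).
\]
\end{Lemma}

\begin{proof}
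First let $\psi$ be a character which is trivial on $G_v$ for all $v\in S$, and let $Q$ be its set of ramified primes.
Take $\Sigma=S\cup Q$ and drop the indices $i,j$.
For $\ell\in Q$ with Frobenius $g_\ell$, we have $a|_{G_\ell}=du_\ell$, where $u_\ell=(g_\ell-1)^{-1}a(g_\ell)$.
The class $\beta_\psi a$ comes from the compactly supported class given by the cocycle $\psi\cup a$ and the local trivializations $w_v=0$ for $v\in S$ and $w_\ell=-\psi\cup u_\ell$ for $\ell\in Q$.
Up to a universal sign, its Poitou--Tate pairing with $b$ is $\sum_{v\in\Sigma}\op{inv}_v(w_v\cup b-\eta)$, for any global cochain $\eta$ with $d\eta=\psi\cup a\cup b$.
Taking $\eta=-\psi\cup c$, we find
\[
\pm\langle\beta_\psi a,b\rangle=\sum_{\ell\in Q}\op{inv}_\ell\big(\psi\cup(c-u_\ell\cup b)\big).
\]
On $G_\ell$, the cochain $c-u_\ell\cup b$ is an unramified cocycle, and its value on $g_\ell$ is the corresponding entry of $e(g_\ell)$.
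Since $\psi$ is ramified at $\ell$, local duality gives
\[
B(\psi)=\sum_{\ell\in Q}x_\ell\, e(g_\ell)\qquad\text{for some }x_\ell\in\F_p^\times .
\]

Now choose one marked prime $\fl_0$ for each value taken by $\sigma_\fl$, and a Frobenius element $g_0$ at $\ell_0$.
If $\sigma_\fl=\sigma_{\fl_0}$ and $\ell\neq\ell_0$, the formula applies to $\psi_\fl-\psi_{\fl_0}$.
So we may take $\mathcal C$ to be the union of the sets $B(\psi_{\fl_0})+\F_p\,e(g_0)$.
\end{proof}

Let $H\subset G_S$ be the subgroup acting trivially on $V$, $\mu_p$ and $\Omega(\rho_{\cyc})$.
Fix $\gamma\in G_S$ acting trivially on $V$ and $\mu_p$, with $t:=\kappa(\gamma)\neq1$.
Put $\theta=t+t^{-1}-2=(t-1)^2/t$, a non-zero element of $T\Omega$.

\begin{Lemma}\label{commutator lemma}
The matrix $c=(c_{ij})$ defines a homomorphism $[H,H]\to M_m(\cK)$, and $e(zg)=e(g)+c(z)$ for $z\in[H,H]$.
Its image $\Delta$ is an $\F_p[\theta]$-module which spans $M_m(\cK)$ over $\cK$.
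\end{Lemma}

\begin{proof}
The $a_i$ and $b_j$ are homomorphisms on $H$, so they vanish on $[H,H]$.
The first two assertions follow from \eqref{heis}.
The same identity shows that $\Delta$ is generated by the matrices
\[
\delta(g,h)=\big(\langle a_i(h),b_j(g)\rangle-\langle a_i(g),b_j(h)\rangle\big)_{i,j},\qquad g,h\in H .
\]
We have $a_i(\gamma h\gamma^{-1})=t\,a_i(h)$ and $b_j(\gamma h\gamma^{-1})=t^{-1}b_j(h)$.
Hence
\begin{align*}
\delta(g,\gamma h\gamma^{-1})+\delta(g,\gamma^{-1}h\gamma)&=(t+t^{-1})\,\delta(g,h),\\
\delta(g,\gamma h\gamma^{-1})-t^{-1}\delta(g,h)&=(t-t^{-1})\big(\langle a_i(h),b_j(g)\rangle\big)_{i,j}.
\end{align*}
The first line shows that $\theta\Delta\subset\Delta$.
By the second, it suffices to show that the vectors $(a_i(h))_i$ span $(V\otimes\cK)^m$, and likewise for the $b_j$.

Their span is $G_S$-stable.
If it were proper, then by absolute irreducibility some non-trivial linear combination $a$ of the $a_i$ would vanish on $H$.
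As $\gamma$ is central in $G_S/H$, we would get $a(\gamma g)=a(g\gamma)$, that is, $(t-1)a(g)=(g-1)a(\gamma)$ for all $g$.
Then $a$ would be a coboundary, a contradiction.
The argument for the $b_j$ is the same.
\end{proof}

Let $U$ be the set of $g\in G_S$ which act trivially on $V$ and $\mu_p$ and satisfy $\rho_{\cyc}(g)\in\Z_p^\times\rho_{\cyc}(\gamma)$.
It is non-empty, open, closed, and stable under conjugation and under multiplication by $H$.
Let $\cU$ be the set of marked primes with Frobenius in $U$.
The next result is modelled on the estimates of J.-P.~Serre in \cite{Ser81}.
Its uniformity in $B_0$ is essential for us.

\begin{Proposition}\label{sparse}
There is a $c_1>0$ such that, uniformly for $B_0\in M_m(\cK)$ and $x\geq3$,
\[
\#\big\{\fl\in\cU:\ N\fl\leq x,\ \det\big(B_0+B(\psi_\fl)\big)=0\big\}\ll x/(\log x)^{1+c_1}.
\]
\end{Proposition}

\begin{proof}
Consider the polynomial $P(M)=\prod_{C\in\mathcal C}\prod_{s\in\F_p^\times}\det(B_0+C+sM)$ on $M_m(\cK)$.
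It is non-zero, and its degree $D$ does not depend on $B_0$.
Scale it so that its coefficients lie in $\Omega$ and one of them is a unit.
By Lemma~\ref{frobenius lemma}, all but $O(1)$ of the primes being counted have their Frobenius class inside
\[
Z=\{g\in U: P(e(g))=0\}.
\]

By \eqref{heis}, the $a_i$, $b_j$ and $-c_{ij}$ give the off-diagonal blocks of a triangular representation of $G_S$ on $\Omega(1)^m\oplus(V^*\otimes\Omega(-\rho_{\cyc}))\oplus\Omega^m$, where $\Omega(1)$ is the Tate twist.
Let $G_n$ be the image of $G_S$ acting on the direct sum of this representation and $\Omega(\rho_{\cyc})$, modulo $T^n$.
Then $|G_n|\leq C_1^{\,n}$ for a constant $C_1$.
For large $n$, the set $U$ is the preimage of a subset of $G_n$.
An element $g\in U$ acts by the scalar $\kappa(g)$, and $\ord_T(\kappa(g)-1)$ is constant on $U$.
So $e$ is bounded on $U$, and any $g$ whose image in $G_n$ lies in the image of $Z$ satisfies
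\begin{equation}\label{small value}
g\in U,\qquad \ord_TP(e(g))\geq n-O(1).
\end{equation}

We bound the Haar measure of this set.
Choose a $\cK$-basis $\delta_1,\dots,\delta_{m^2}$ of $M_m(\cK)$ inside $\Delta$.
For $g\in U$, put $P_g(\mathbf t)=P(e(g)+\sum t_i\delta_i)$.
This change of variables and its inverse have bounded coefficients, so $P_g$ has a coefficient of valuation $O(1)$.
Let $\mathcal T_r$ be the set of the $p^r$ polynomials in $\theta$ over $\F_p$ of degree less than $r$.
Differences of distinct elements of $\mathcal T_r$ have valuation less than $r\ord_T\theta$.
By Lagrange interpolation, a polynomial in one variable of degree at most $D$, with a coefficient of valuation at most $u$, has valuation at most $u+Dr\ord_T\theta$ at all but $D$ points of $\mathcal T_r$.
Apply this to one variable at a time.
We find a constant $C_2$ such that $\ord_TP_g(\mathbf t)\leq C_2r$ for all but a proportion $m^2Dp^{-r}$ of the points $\mathbf t\in\mathcal T_r^{m^2}$.
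By Lemma~\ref{commutator lemma}, $P_g(\mathbf t)=P(e(z_{\mathbf t}g))$ for some $z_{\mathbf t}\in[H,H]$ independent of $g$.
Averaging over $\mathbf t$ and using the invariance of Haar measure, we see that $\{g\in U:\ord_TP(e(g))>C_2r\}$ has measure at most $m^2Dp^{-r}$.
By \eqref{small value}, the image of $Z$ has density $O(p^{-n/C_2})$ in $G_n$.

Take $n=\lfloor c'\log\log x\rfloor$, with $c'>0$ so small that $|G_n|\leq(\log x)^{1/10}$.
The field $F_n$ cut out by $G_n$ is unramified over $K$ outside $S$.
Hence its discriminant satisfies $\log|d_{F_n}|\ll|G_n|\log(2|G_n|)$ (see \cite[Proposition~6]{Ser81}), and $\log x\geq10[F_n:\Q](\log|d_{F_n}|)^2$ for large $x$.
In this range, the effective Chebotarev theorem \cite{LO77} bounds the number of primes of norm at most $x$ with Frobenius in a conjugacy class $C$ by
\[
2\,\frac{|C|}{|G_n|}\op{Li}(x)+O\Big(x\exp\big(-c''\sqrt{\log x/[F_n:\Q]}\big)\Big),
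\]
with $c''>0$ absolute.
The factor $2$ absorbs a possible exceptional zero.
Summing over the classes contained in the image of $Z$ gives the result.
\end{proof}

\section{Generic Vanishing of Selmer Groups}\label{sec main}
We now state the result from which the theorems of the introduction will be deduced.
In this section we reduce it to a counting problem, which is solved in the next.

\begin{Th}\label{main theorem}
Suppose that Assumptions~\ref{ass K} and \ref{ass V} hold.
For almost all cyclic extensions $L/K$ of degree $p$, we have $H^1_f(L,V,\rho)=0$ for all $\rho$ in a dense open subset of $\Hom(G_L,\Z_p)$.
\end{Th}

Let $\chi$ be a non-zero character, $L$ the field it cuts out, and $Q$ the set of primes outside $S$ at which it ramifies.

\begin{Defi}\label{partner}
A character $\psi$ is a \emph{partner} of $\chi$ if
\begin{enumerate}
\item $\psi\notin\F_p\chi$,
\item $\psi$ is unramified outside $S\cup Q$,
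\item for each $\ell\in Q$, the restriction $\psi|_{G_\ell}$ is a multiple of $\chi|_{G_\ell}$.
\end{enumerate}
We say that $\chi$ is \emph{good} if none of its partners is degenerate.
\end{Defi}

If $\psi$ is a partner of $\chi$, then so is $\psi+s\chi$ for every $s\in\F_p$.
Let $\cO=\Z_p[\zeta]$ and $\pi=\zeta-1$, and let $g$ act on $\cO(\chi)=\cO$ by $\zeta^{\chi(g)}$.

\begin{Lemma}\label{lifting lemma}
There is a continuous cocycle $\alpha:G_{S\cup Q}\to\cO(\chi)$ whose reduction modulo $\pi$ is a partner of $\chi$.
\end{Lemma}

\begin{proof}
Put $M=H^1(G_{S\cup Q},\cO(\chi))$.
By the Euler characteristic formula, the $\cO$-rank of $M$ is at least the number of complex places of $K$, so it is positive.
The torsion submodule of $M$ is $H^0(G_{S\cup Q},\cO(\chi)\otimes\Q_p/\Z_p)\simeq\cO/\pi$.
It is generated by the cocycle $\alpha_0=(\zeta^\chi-1)/\pi$, which reduces to $\chi$.
Thus $M/\pi M$ has dimension at least two, and it injects into $H^1(G_{S\cup Q},\F_p)$.
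Choose $\alpha$ with reduction $\psi\notin\F_p\chi$.

For $\ell\in Q$, inertia acts non-trivially on $\cO(\chi)$, so $H^1(K_\ell,\cO(\chi))$ is torsion.
As above, it is generated by $\alpha_0$.
Hence $\psi|_{G_\ell}$ is a multiple of $\chi|_{G_\ell}$.
\end{proof}

\begin{Proposition}\label{certificate}
If $\chi$ is good, then $H^1_f(L,V,\rho)=0$ for all $\rho$ in a dense open subset of $\Hom(G_L,\Z_p)$.
\end{Proposition}

\begin{proof}
Let $\alpha$ be as in Lemma~\ref{lifting lemma}, and let $\psi$ be its reduction.
Let $\op{tr}:\cO\to\Z_p$ be the negative of the trace, so that $\op{tr}(\zeta^j)=1$ for $j\in\F_p^\times$ and $\op{tr}(1)=1-p$.
Then $\rho'=\op{tr}\circ\,\alpha|_{G_L}$ lies in $\Hom(G_L,\Z_p)$.
Put $R=k\llbracket T,Y\rrbracket$.
The representation induced from the character $\kappa\cdot(1+Y)^{\rho'}$ of $G_L$ is the module $N$ of functions $f:\F_p\to R$, with the action
\[
(gf)(j)=\kappa(g)\,(1+Y)^{\op{tr}(\zeta^j\alpha(g))}\,f(j+\chi(g)).
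\]
By Shapiro's lemma and Lemma~\ref{generic lemma}, it suffices to show that $H^1(C_K(V,N))\otimes_R\op{Frac}R=0$.
We do this by passing to a lattice on which $G_K$ acts by $\kappa$ modulo $Y$.

Apart from the scalar $\kappa$, the action factors through the homomorphism $(\alpha,\chi):G_K\to\cO\rtimes\F_p$.
The target is topologically generated by $x=(0,1)$ and $y=(1,0)$, which act by
\[
(xf)(j)=f(j+1),\qquad (yf)(j)=(1+Y)^{\op{tr}(\zeta^j)}f(j).
\]
Let $N'\subset N$ be spanned by the functions $f_i(j)=Y^i\binom{j}{i}$ for $0\leq i\leq p-1$, and put $f_{-1}=0$.
Then $N'[1/Y]=N[1/Y]$.
The indicator function of $0$ is $\sum_i(-1)^i\binom ji$, and $(1+Y)^p=1+Y^p$.
It follows that
\begin{gather*}
xf_i=f_i+Yf_{i-1},\qquad yf_i=(1+Y)f_i\quad(i\geq1),\\
yf_0=(1+Y)\Big(f_0-\frac1{1+Y^p}\sum_{i=0}^{p-1}(-1)^iY^{p-i}f_i\Big).
\end{gather*}
So $N'$ is stable, and $x$ and $y$ act trivially on $N'/YN'$.
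On $N'/Y^2N'$ we have $y=1+YA_1$ and $x=1+YA_2$, where
\[
A_1f_0=f_0-f_{p-1},\qquad A_1f_i=f_i\quad(i\geq1),\qquad A_2f_i=f_{i-1}.
\]
Hence $g\in G_K$ acts on $N'/Y^2N'$ by $\kappa(g)\big(1+Y(\psi(g)A_1+\chi(g)A_2)\big)$.

Localize $C_K(V,N')$ at the prime $(Y)$.
We get a perfect complex over a discrete valuation ring with residue field $\cK$.
Its reduction has cohomology $H^i_f(K,V,\rho_{\cyc})\otimes k^p$.
It is therefore represented by a map of free modules in degrees $1$ and $2$, which is congruent modulo $Y^2$ to $Y$ times
\[
\beta_\psi\otimes A_1+\beta_\chi\otimes A_2 .
\]
It remains to show that this last map is injective.

Suppose that it kills $\sum v_i\otimes f_i$.
Then
\[
\beta_\psi v_i+\beta_\chi v_{i+1}=0\quad(0\leq i\leq p-2),\qquad \beta_\psi(v_{p-1}-v_0)=0 .
\]
As $\chi$ is good, $\beta_{\psi+s\chi}=\beta_\psi+s\beta_\chi$ is injective for all $s\in\F_p$.
Taking $s=0$ gives $v_{p-1}=v_0$.
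For $s\in\F_p^\times$, multiply the $i$-th equation by $s^{-i}$ and add.
Since $s^{p-1}=1$, we obtain
\[
(\beta_\psi+s\beta_\chi)\sum_{i=0}^{p-2}s^{-i}v_i=0 .
\]
So these $p-1$ sums vanish, and therefore all the $v_i$ vanish.
\end{proof}

\section{Character Sum Calculations}\label{sec count}
In view of Proposition~\ref{certificate}, we have to show that almost all characters are good.
We may assume that $m\geq1$.
Implied constants depend on the data fixed in Section~\ref{sec prelim}, and $X$ is large.

\subsection{Simplification of the count}
Put $K'=K(\zeta)$ and $\nu=(p-1)/[K':K]$, a positive integer.
Then $\sum_{N\fl\leq x}1/N\fl=\nu\log\log x+O(1)$.
A \emph{configuration} is a finite set $Q$ of marked primes with distinct underlying primes.
Write $NQ=\prod_{\fl\in Q}N\fl$.
Every character can be written uniquely as
\[
\chi=\varphi_0+\sum_{\fl\in Q}\psi_\fl,
\]
where $Q$ is a configuration and $\varphi_0$ lies in the finite group $H^1(G_S,\F_p)$.
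The norm of the conductor of $\chi$ lies between $NQ$ and a constant multiple of $NQ$.

The series $\sum_QNQ^{-s}$ is $\zeta_{K'}(s)^\nu$ times an Euler product which converges absolutely for $\op{Re}s>1/2$ and is non-zero at $s=1$.
By Delange's Tauberian theorem, the number of $Q$ with $NQ\leq X$ has order of magnitude
\[
M(X):=X(\log X)^{\nu-1}.
\]
So we must show that, for some $c>0$, only $O(M(X)(\log X)^{-c})$ characters with $NQ\leq X$ fail to be good.
We use the standard upper bound for non-negative multiplicative functions \cite[Theorem~01]{HT88}.
It gives, uniformly for functions $0\leq h\leq2$ on the marked primes,
\begin{equation}\label{HT}
\sum_{NQ\leq X}\prod_{\fl\in Q}h(\fl)\ll\frac{X}{\log X}\exp\Big(\sum_{N\fl\leq X}\frac{h(\fl)}{N\fl}\Big).
\end{equation}

Put $\cL=\log\log X$ and $y=\exp(\cL^2)$.
Write $Q=Q_0\sqcup Q_1$, where $Q_0$ consists of the elements of norm at most $y$.
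Let $0<\varepsilon<1/(4\log p)$ be a constant to be chosen later.
Call $Q$ \emph{moderate} if
\[
NQ\leq X,\qquad |Q|\leq3\nu\cL,\qquad|Q_0|\leq\varepsilon\cL .
\]
By \eqref{HT}, the sums of $2^{|Q|}$ and of $2^{|Q_0|}$ over $NQ\leq X$ are $O(M(X)(\log X)^\nu)$ and $O(M(X)\cL^{2\nu})$, respectively.
Hence all but $O(M(X)(\log X)^{-\varepsilon/2})$ of these configurations are moderate.

A partner of $\chi$ has the form $\psi=\varphi+\sum_{\fl\in Q}s_\fl\psi_\fl$, with $\varphi\in H^1(G_S,\F_p)$ and $\mathbf s=(s_\fl)\in\F_p^Q$.
The character $\psi-s_\fl\chi$ is unramified at $\ell$.
Condition (3) of Definition~\ref{partner} says that
\begin{equation}\label{rows}
r_\fl:=(\varphi-s_\fl\varphi_0)(\ell)+\sum_{\fl'\in Q\setminus\{\fl\}}(s_{\fl'}-s_\fl)\,\psi_{\fl'}(\ell)
\end{equation}
vanishes for every $\fl\in Q$.

\begin{Lemma}\label{constant case}
The number of $\chi$ with $Q$ moderate which have a partner with $\mathbf s$ constant on $Q_1$ is $O(M(X)(\log X)^{-1/5})$.
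\end{Lemma}

\begin{proof}
Subtracting a multiple of $\chi$ from the partner, we get a non-zero character $\psi_0$ which is unramified outside $S\cup Q_0$ and has $\psi_0(\ell)=0$ for all $\fl\in Q_1$.
Fix $Q_0$ and $\psi_0$, and note that $NQ_0\leq\exp(\cL^3)$.
Since $p\nmid[K':K]$, each $\xi=\zeta^{j\psi_0}|_{G_{K'}}$ with $j\in\F_p^\times$ is a non-trivial Hecke character of $K'$, with conductor of norm $\exp(O(\cL^3))$.
Hence $|L(1+1/\log X,\xi)|\leq\cL^{O(1)}$, and so
\[
\op{Re}\sum_{N\fL\leq X}\frac{\xi(\fL)}{N\fL}\leq O(\log\cL),
\]
where $\fL$ runs over the primes of $K'$.
By orthogonality, the sum of $1/N\fl$ over the $\fl$ with $y<N\fl\leq X$ and $\psi_0(\ell)=0$ is at most $\nu\cL/p+O(\log\cL)$.
By \eqref{HT}, the number of possible $Q_1$ is
\[
\ll \frac{M(X)}{NQ_0}(\log X)^{-\nu/2}\cL^{O(1)}.
\]
For each $Q_0$ there are $O(p^{\varepsilon\cL})=O((\log X)^{1/4})$ characters $\psi_0$, and $\sum_{Q_0}1/NQ_0\ll\cL^{2\nu}$.
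The lemma follows.
\end{proof}

Let $D(\varphi,Q,\mathbf s)$ be $1$ if $\varphi+\sum s_\fl\psi_\fl$ is degenerate, and $0$ otherwise.
For the remaining characters we keep only the equations $r_\fl=0$ with $\fl\in Q_1$.
Thus the number of those which are not good is at most
\begin{equation}\label{main sum}
\mathcal N=\sum_{\varphi_0,\varphi}\ \sum_{Q\text{ moderate}}\ \sideset{}{'}\sum_{\mathbf s\in\F_p^Q}D(\varphi,Q,\mathbf s)\ p^{-|Q_1|}\sum_{\mathbf w\in\F_p^{Q_1}}\zeta^{\sum_{\fl\in Q_1}w_\fl r_\fl}.
\end{equation}
The dash means that $\mathbf s$ is not constant on $Q_1$, and $\zeta$ is now viewed as a complex number.

For each $\ell\notin S$ with $N\ell\equiv1\pmod p$, choose a prime $\fL$ of $K'$ above $\ell$ and a generator $\varpi_\ell$ of $\ell\cO_S$.
Write the $p$-th power residue symbol at $\fL$ as $\zeta^{\tau_\fL}$.
For a marked prime $\fl=(\ell,\tau)$, there is a unique $x_\fl\in\F_p^\times$ with $\tau=x_\fl\tau_\fL$.

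\begin{Defi}
Given $\mathbf s$ and $\mathbf w$, two elements $\fl,\fl'\in Q_1$ are \emph{linked} if $s_\fl\neq s_{\fl'}$ and $w_\fl/x_\fl\neq w_{\fl'}/x_{\fl'}$.
\end{Defi}

Write $\mathcal N=\mathcal N_0+\mathcal N_1$, where $\mathcal N_0$ consists of the terms with no linked pair.

\subsection{The terms with no linked pair}
The next lemma says that a random character unramified outside $S\cup Q$ is rarely degenerate.

\begin{Lemma}\label{average lemma}
There is a $c_2>0$, independent of $\varepsilon$, such that for each $\varphi$,
\[
\sum_{NQ\leq X}p^{-|Q|}\sum_{\mathbf s\in\F_p^Q}D(\varphi,Q,\mathbf s)\ll M(X)(\log X)^{-c_2}.
\]
\end{Lemma}

\begin{proof}
Let $\cU'$ consist of the elements of $\cU$ of norm greater than $\exp(\sqrt{\log X})$.
By the Chebotarev density theorem, $\sum_{\fl\in\cU',\,N\fl\leq X}1/N\fl\gg\cL$.
The vectors $\mathbf s$ which vanish on $Q\cap\cU'$ contribute at most $\sum_Qp^{-|Q\cap\cU'|}$.
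By \eqref{HT}, this is smaller than $M(X)$ by a power of $\log X$.

In every other term, $Q=Q'\sqcup\{\fl\}$ with $\fl\in\cU'$ and $s_\fl\neq0$.
Fix $Q'$ and the entries of $\mathbf s$, and put $x=X/NQ'$, so that $\log x\geq\sqrt{\log X}$.
Since $B$ is additive, Proposition~\ref{sparse} shows that the number of $\fl$ with $D=1$ is
\[
\ll x/(\log x)^{1+c_1}\ll(\log X)^{-c_1/2}\,\#\{\fl:N\fl\leq x\}.
\]
Finally, the number of pairs $(Q',\fl)$ with $NQ'\cdot N\fl\leq X$ is
\[
\ll\sum_{N\fl\leq X}M(X)/N\fl\ll\cL\,M(X).\qedhere
\]
\end{proof}

Suppose that $\mathbf s$ is not constant on $Q_1$.
Then the graph on $Q_1$ joining $\fl$ and $\fl'$ when $s_\fl\neq s_{\fl'}$ is connected.
So if no pair is linked, $w_\fl/x_\fl$ is constant, and there are only $p$ such vectors $\mathbf w$.
As $p^{-|Q_1|}\leq p^{\varepsilon\cL}p^{-|Q|}$, Lemma~\ref{average lemma} gives
\begin{equation}\label{N0}
|\mathcal N_0|\ll M(X)(\log X)^{\varepsilon\log p-c_2}.
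\end{equation}

\subsection{The terms with a linked pair}
Fix $s,s',w,w'\in\F_p$ and $x,x'\in\F_p^\times$ with $s\neq s'$ and $w/x\neq w'/x'$.
In the next two lemmas, $\fl$ and $\fl'$ run over marked primes with $x_\fl=x$, $x_{\fl'}=x'$ and $\ell\neq\ell'$.
By \eqref{rows}, the part of the exponent in \eqref{main sum} which involves both members of such a pair is
\[
\Phi(\fl,\fl')=(s'-s)\big(w\,\psi_{\fl'}(\ell)-w'\psi_\fl(\ell')\big).
\]

\begin{Lemma}\label{bilinear}
There is a $c_3>0$ such that, for all $Z,Z'\geq2$ and all functions $u,u'$ bounded by $1$,
\[
\sum_{N\fl\leq Z}\ \sum_{N\fl'\leq Z'}u(\fl)u'(\fl')\zeta^{\Phi(\fl,\fl')}\ll ZZ'\min(Z,Z')^{-c_3}.
\]
\end{Lemma}

\begin{proof}
By symmetry, assume that $Z'\leq Z$.
We may also fix the value of $\sigma_\fl$.
Let $\xi_{\ell'}\in\Hom(G_{K'},\F_p)$ be the Kummer character of $\varpi_{\ell'}$.
Artin reciprocity, applied to $\psi_\fl$ and $\varpi_{\ell'}$, gives
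\[
\psi_\fl(\ell')=-x\,\xi_{\ell'}(\fL)-\sigma_\fl(\varpi_{\ell'}).
\]
The last term can be absorbed into $u'$.
We may therefore replace $\zeta^{\Phi(\fl,\fl')}$ by $\eta_{\fl'}(\fL)$, where
\[
\eta_{\fl'}=\zeta^{(s'-s)(w\psi_{\fl'}+w'x\,\xi_{\ell'})}.
\]
This is a ray class character of $K'$ modulo $\mathfrak m\ell'$, for a fixed modulus $\mathfrak m$ supported on $S$.
On the units at $\fL'$, the characters $\psi_{\fl'}$ and $\xi_{\ell'}$ restrict to $x'\tau_{\fL'}$ and $-\tau_{\fL'}$, the latter by the skew-symmetry of the Hilbert symbol.
Since $wx'\neq w'x$, the character $\eta_{\fl'}$ is ramified at $\fL'$.
Hence $\eta_{\fl'}\overline{\eta_{\fl''}}$ is non-trivial for $\ell'\neq\ell''$, and its modulus has norm $O(Z'^{2(p-1)})$.

By Landau's form of the P\'olya--Vinogradov inequality \cite{Lan18}, there is a $c_4>0$ such that a non-trivial ray class character of $K'$, to a modulus of norm $q$, has sum $O(qW^{1-c_4})$ over the ideals of norm at most $W$.
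Fix an integer $j\geq2p/c_4$ and put $W=Z^j$.
Let $S_{\fl'}=\sum_{\fl}u(\fl)\eta_{\fl'}(\fL)$.
Expanding the $j$-th power,
\[
\sum_{\fl'}|S_{\fl'}|^j=\sum_{N\mathfrak n\leq W}A_{\mathfrak n}\sum_{\fl'}\epsilon_{\fl'}\eta_{\fl'}(\mathfrak n),\qquad|A_{\mathfrak n}|\leq j!,\quad|\epsilon_{\fl'}|=1 .
\]
By Cauchy's inequality, this is
\[
\ll W^{1/2}\big(Z'W+Z'^{2p}W^{1-c_4}\big)^{1/2}\ll WZ'^{1/2}.
\]
H\"older's inequality now gives $\sum_{\fl'}|S_{\fl'}|\ll ZZ'^{1-1/(2j)}$.
\end{proof}

The weight $D$ in \eqref{main sum} is not a product of functions of the individual primes.
We separate the variables by using the fact that it is defined by an equation of bounded degree.

\begin{Lemma}\label{weighted bilinear}
Let $J>0$, $X'\leq X$ and $B_0\in M_m(\cK)$, and let $u,u'$ be bounded by $1$.
Let $D(\fl,\fl')$ be the indicator function of the condition $\det\big(B_0+sB(\psi_\fl)+s'B(\psi_{\fl'})\big)=0$.
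Then, uniformly in $X'$, $B_0$, $u$ and $u'$,
\[
\sum_{\substack{N\fl,\,N\fl'>y\\ N\fl\cdot N\fl'\leq X'}}u(\fl)u'(\fl')D(\fl,\fl')\zeta^{\Phi(\fl,\fl')}\ll_J X'(\log X)^{-J}.
\]
\end{Lemma}

\begin{proof}
We may assume that $X'\geq y^2$.
Put $\delta=(\log X)^{-J}$, and cover $(y,X]$ by $O(\delta^{-1}\log X)$ disjoint intervals $(Z,(1+\delta)Z]$ with $Z\geq y$.
Each integer is of the form $N\fl\cdot N\fl'$ for $O(1)$ pairs.
So the products of two intervals which cross the boundary $N\fl\cdot N\fl'=X'$ contribute $O(\delta X')$.

Let $I\times I'$ be the set of pairs in one of the other products.
For each $\fl\in I$, the set $\{\fl'\in I':D(\fl,\fl')=1\}$ is cut out by a polynomial of degree at most $m$ in the entries of $B(\psi_{\fl'})$.
Let $d$ be the dimension of the $\cK$-space of all such polynomials.
If these sets shatter a subset of $I'$, then the evaluations at the corresponding matrices are linearly independent.
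Hence the family has Vapnik--Chervonenkis dimension at most $d$.
By Haussler's packing theorem \cite{Hau95}, any subfamily whose members differ pairwise in more than $\delta|I'|$ elements has size $O_d(\delta^{-d})$.
Choose a maximal such subfamily, and replace each set by a member of it which differs in at most $\delta|I'|$ elements.
This changes the sum over $I\times I'$ by at most $\delta|I||I'|$, and hence the whole sum by $O(\delta X')$.

The sum over $I\times I'$ is now a sum of $O(\delta^{-d})$ sums of the kind treated in Lemma~\ref{bilinear}.
Each of them is $O(X'y^{-c_3})$.
In all there are $(\log X)^{O_J(1)}$ of them, while $y^{c_3}=(\log X)^{c_3\cL}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
We estimate $\mathcal N_1$.
Fix $\varphi_0$, $\varphi$, $Q_0$ and $n=|Q_1|$.
Write the sum over $Q_1$ as $1/n!$ times a sum over ordered tuples $(\fl_1,\dots,\fl_n)$.
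Fix the vectors $\mathbf s$, $\mathbf w$ and $(x_{\fl_i})_i$.
There are $(\log X)^{O(1)}$ choices for them, because $Q$ is moderate.
They determine which pairs of indices are linked, and we may suppose that $(1,2)$ is linked.
Fix $\fl_3,\dots,\fl_n$ as well.
The sum over $(\fl_1,\fl_2)$ then has the form considered in Lemma~\ref{weighted bilinear}, with $X'=X/(NQ_0\cdot N\fl_3\cdots N\fl_n)$.
Since
\[
\sum_{Q_0}\frac1{NQ_0}\sum_{n\geq2}\frac1{n!}\Big(\sum_{N\fl\leq X}\frac1{N\fl}\Big)^{n-2}\ll(\log X)^{2\nu},
\]
we obtain $\mathcal N_1\ll_J X(\log X)^{O(1)-J}$, where the exponent $O(1)$ does not depend on $J$.

Take $J$ large, and choose $\varepsilon$ so that $\varepsilon\log p<c_2/2$.
By \eqref{N0}, we get $\mathcal N\ll M(X)(\log X)^{-c_2/2}$.
Together with Lemma~\ref{constant case} and the bound for configurations that are not moderate, this shows that all but $O(M(X)(\log X)^{-c})$ characters with $NQ\leq X$ are good, for some $c>0$.
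Proposition~\ref{certificate} completes the proof.
\end{proof}

\section{Selmer Groups of Abelian Varieties}\label{sec av}
Let $A_{/K}$ be an abelian variety of dimension $g$.
For a $\Z_p$-extension $F_\infty$ of a finite extension $F$ of $K$, let $\fX(A/F_\infty)$ be the Pontryagin dual of the $p$-primary Selmer group $\Sel(A/F_\infty)$.

For $v\mid p$, let $C_v\subset A[p^\infty]$ be the subgroup introduced by Coates--Greenberg \cite[\S4]{CG96}.
It is the smallest $G_v$-stable subgroup such that inertia acts on $A[p^\infty]/C_v$ through a finite quotient.
It is divisible.
Its corank $h_v$ is the height of the formal group of $A$ over any finite extension of $K_v$ where $A$ is semistable, so $g\leq h_v\leq2g$.
Put
\[
\tau(A/F)=\sum_{w\mid p}[F_w:\Q_p]\,(h_w-g).
\]
This is the conjectured $\Lambda$-rank of $\fX(A/F^{\cyc})$ (see \cite[Conjecture~1.8]{Gre99} for elliptic curves).
It is zero if $A$ has good ordinary reduction above $p$.
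For an elliptic curve, $h_w-g$ is $1$ at the potentially supersingular primes and $0$ at the others.

The module $A[p]$, with the subspaces $C_v[p]$, is a datum of index $\tau(A/K)$.
Let $V_A$ be its dual, which has index $-\tau(A/K)\leq0$.
In what follows, $\Sigma$ contains the primes of bad reduction.

\begin{Lemma}\label{comparison}
Let $\rho:G_F\to\Z_p$ be regular and surjective, with fixed field $F_\infty$.
If $H^1_f(F,V_A,\rho)=0$, then $\fX(A/F_\infty)$ has $\Lambda$-rank $\tau(A/F)$ and $\mu$-invariant zero.
\end{Lemma}

\begin{proof}
The automorphism $1+T\mapsto(1+T)^{-1}$ shows that $\dim H^1_f$ is unchanged when $\rho$ is replaced by $-\rho$.
So \eqref{duality} gives $\dim H^1_f(F,A[p],\pm\rho)=\tau(A/F)$.

There are finitely many primes $w$ of $F_\infty$ above $\Sigma$, and $F_{\infty,w}$ is deeply ramified if $w\mid p$.
By \cite[Proposition~4.3]{CG96}, the Kummer image at $w\mid p$ is the image of $H^1(F_{\infty,w},C_w)$.
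Hence, with $F_\Sigma$ the field whose Galois group over $F$ is $G_\Sigma$, the group $\Sel(A/F_\infty)$ is the kernel of
\[
H^1(F_\Sigma/F_\infty,A[p^\infty])\to\bigoplus_{w\mid p}H^1(F_{\infty,w},A[p^\infty]/C_w)\oplus\bigoplus_{w\nmid p}H^1(F_{\infty,w},A[p^\infty]).
\]
By the Euler characteristic formulas, the source has $\Lambda$-corank at least $g[F:\Q]$, and the target has corank $\sum_{v\mid p}[F_v:\Q_p](2g-h_v)$.
Thus $\rank_\Lambda\fX(A/F_\infty)\geq\tau(A/F)$.

On the other hand, all the groups $H^0$ that occur are cofinitely generated over $\Z_p$.
So the Kummer sequences and Shapiro's lemma identify $\Sel(A/F_\infty)[p]$, up to finite groups, with the first cohomology of $C_F(A[p],\Omega(\pm\rho))\otimes^{\mathbf L}_\Omega\cK/\Omega$.
The $\Omega$-corank of the latter is $\dim H^1_f(F,A[p],\pm\rho)$.
Therefore $\fX(A/F_\infty)/p$ has rank $\tau(A/F)$ over $\Lambda/p$, and \eqref{rank mu} gives both assertions.
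\end{proof}

\begin{Lemma}\label{large p}
For all but finitely many $p$, the datum $V_A$ is a direct sum of data, over finite fields of characteristic $p$, which satisfy Assumption~\ref{ass V}.
\end{Lemma}

\begin{proof}
Let $A'$ be the dual abelian variety, $\mathbb T=T_pA'$ and $\mathcal E=\op{End}_K(A')$, so that $V_A=\mathbb T/p$.
For large $p$, the ring $\mathcal E\otimes\Z_p$ is a product of matrix algebras over unramified extensions of $\Z_p$.
Moreover, by theorems of G.~Faltings and Yu.~Zarhin \cite{Zar85}, the module $\mathbb T/p$ is then semisimple with commutant $\mathcal E\otimes\F_p$.
Write $1\in\mathcal E\otimes\Z_p$ as a sum of primitive orthogonal idempotents $\epsilon$.
Each $\epsilon V_A$ is absolutely irreducible over the field $\epsilon(\mathcal E\otimes\F_p)\epsilon$.

The subspace of $V_A$ at $v\mid p$ is the reduction of $\mathbb T_v^+=(T_pC_v)^\perp$, which is stable under $\mathcal E$.
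So $V_A=\bigoplus\epsilon V_A$ as a datum.
An open subgroup of inertia acts on $\mathbb T_v^+$ by the cyclotomic character.
The Hodge--Tate decomposition thus gives $\rank\epsilon\mathbb T_v^+\leq\dim_{K_v}\epsilon(\op{Lie}A'\otimes_KK_v)$.
The trace of an element of $\mathcal E$ on the $\Q$-vector space $\op{Lie}A'$ is $[K:\Q]/2$ times its trace on $\mathbb T$.
Hence
\[
\sum_{v\mid p}[K_v:\Q_p]\rank\epsilon\mathbb T_v^+\leq\tfrac12[K:\Q]\rank\epsilon\mathbb T .
\]
A complex conjugation commutes with $\mathcal E$ and exchanges the two Hodge components, so it has trace zero on $\epsilon\mathbb T$.
The right-hand side therefore equals $\sum_{v\mid\infty}\dim_{\F_p}(\epsilon V_A)^{G_v}$, and the index of $\epsilon V_A$ is at most zero.
\end{proof}

\begin{Th}\label{thm av}
Suppose that Assumption~\ref{ass K} holds, and that either
\begin{enumerate}
\item $A[p]$ is absolutely irreducible, or
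\item $p$ lies outside a finite set of primes depending only on $A_{/K}$.
\end{enumerate}
Then for almost all cyclic extensions $L/K$ of degree $p$ and a generic $\Z_p$-extension $L_\infty/L$, the module $\fX(A/L_\infty)$ has $\Lambda$-rank $\tau(A/L)$ and $\mu$-invariant zero.
If $\tau(A/K)=0$, it is finitely generated over $\Z_p$, and the rank of $A$ is bounded in $L_\infty/L$.
\end{Th}

\begin{proof}
Apply Theorem~\ref{main theorem} to $V_A$, or to each summand in Lemma~\ref{large p}.
A finite intersection of dense open sets is dense and open.
So for almost all $L$, we have $H^1_f(L,V_A,\rho)=0$ on a dense open set of regular $\rho$, and Lemma~\ref{comparison} applies.
When $\tau(A/K)=0$, the rank of $A$ over each layer is at most the $\Z_p$-rank of $\fX(A/L_\infty)$.
\end{proof}

Theorem~\ref{thm elliptic} is the case $g=1$ of (1).

\section{Class Groups and Kida's Formula}\label{sec class}
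If $V_v^+=0$ for all $v\mid p$, then the index of $V$ is negative.
For such local conditions no irreducibility is needed.

\begin{Th}\label{thm fine}
Suppose that Assumption~\ref{ass K} holds.
Let $M/K$ be any finite extension and $A_{/K}$ any abelian variety.
For almost all cyclic extensions $L/K$ of degree $p$ and a generic $\Z_p$-extension $L_\infty/L$, the following hold.
\begin{enumerate}
\item The classical invariant $\mu(ML_\infty/ML)$ is zero.
\item The fine Selmer group of $A$ over $L_\infty$ is cofinitely generated over $\Z_p$.
\end{enumerate}
\end{Th}

\begin{proof}
Let $W$ be a finite $\F_p[G_K]$-module, viewed as a datum with $W_v^+=0$.
Choose a finite field $k$ over which the composition factors of $W\otimes k$ are absolutely irreducible.
Theorem~\ref{main theorem} applies to each of them.
By the long exact sequences in cohomology, for almost all $L$ we have $H^1_f(L,W,\rho)=0$ on a dense open set of regular $\rho$.
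As in the proof of Lemma~\ref{comparison}, it follows that only finitely many classes in $H^1(L_\Sigma/L_\infty,W)$ are locally trivial above $p$.

For $W=A[p]$, this shows that the $p$-torsion subgroup of the fine Selmer group is finite, which is (2).

For (1), take $W=\op{Ind}_M^K\F_p$.
Let $\mathcal Y$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $ML_\infty$, and let $\mathcal Y'$ be its quotient by the decomposition groups above $p$.
By Shapiro's lemma, $\Hom(\mathcal Y',\F_p)$ is finite.
There are finitely many primes above $p$ in $ML_\infty$, and their decomposition groups in $\mathcal Y$ are procyclic.
So $\mathcal Y/p$ is finite, and $\mu=0$.
\end{proof}

Theorem~\ref{thm class} is the case $M=K$.

\begin{Remark}
The word ``generic'' cannot be replaced by ``every''.
Let $K$ be imaginary quadratic, with anticyclotomic $\Z_p$-extension $K^{\mathrm{ac}}$.
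Iwasawa's construction \cite{Iwa73} gives $\mu(LK^{\mathrm{ac}}/L)>0$ as soon as $L/K$ is ramified at sufficiently many primes which are inert over $\Q$.
A positive proportion of the fields $L$ have this property.
\end{Remark}

Finally, we return to Kida's formula.

\begin{Cor}\label{cor kida}
Let $p\geq5$, let $K$ have a complex place, and let $E_{/K}$ be an elliptic curve with good ordinary reduction above $p$ and with $E[p]$ absolutely irreducible.
For almost all $L$, there is a dense $G_\delta$ set of $\Z_p$-extensions $L_\infty/L$ with the following property.
For every finite Galois $p$-extension $L'/L$ disjoint from $L_\infty$, the Selmer group of $E$ over $L'_\infty=L'L_\infty$ is cofinitely generated over $\Z_p$, and
\[
\lambda(E/L'_\infty)=[L':L]\,\lambda(E/L_\infty)+\sum_{w\in\mathcal P_1}(e_w-1)+2\sum_{w\in\mathcal P_2}(e_w-1).
\]
Here $e_w$ is the ramification index of $w$ in $L'_\infty/L_\infty$.
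The set $\mathcal P_1$ consists of the primes $w\nmid p$ of $L'_\infty$ where $E$ has split multiplicative reduction.
The set $\mathcal P_2$ consists of the primes $w\nmid p$ where $E$ has good reduction and $E(L'_{\infty,w})[p]\neq0$.
\end{Cor}

\begin{proof}
Since $E(K)[p]=0$, we have $E(L)[p]=0$ and then $E(L')[p]=0$.
Under this condition, Kundu--Ray \cite[\S4]{KR22} prove both assertions provided that $\Sel(E/L_\infty)$ is cotorsion with $\mu=0$, that the primes above $p$ ramify in $L_\infty$, and that every finite prime of $L$ is finitely decomposed in $L_\infty$.
By Theorem~\ref{thm av}, the first condition holds on a dense open set.
The other two hold for $L^{\cyc}$, and so they fail only on a countable union of proper linear subspaces.
The result follows from the Baire category theorem.
\end{proof}

\end{document}
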